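\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\PD}{\mathrm{PD}}

\title{Homeomorphism types of homotopy equivalent smooth $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a homotopy type can contain infinitely many homeomorphism types of closed smooth orientable $4$-manifolds, and that this persists when both the simple homotopy type and the smooth $h$-cobordism class are fixed. This answers two questions of Kasprowski, Powell and Ray. The examples are ends of $h$-cobordisms whose torsions are permuted by a simple homotopy automorphism, no non-zero power of which is induced by an $h$-cobordism.
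\end{abstract}
\maketitle

\section{Introduction}

\subsection{The main result}
By Freedman's theorem \cite{Fre}, a closed smooth simply connected $4$-manifold is determined up to homeomorphism by its homotopy type. This fails for other fundamental groups, as the products $S^1\times L(7,1)$ and $S^1\times L(7,2)$ show \cite{Tur}. This paper is about the extent of the failure: how many homeomorphism types of closed smooth $4$-manifolds can one homotopy type contain?

When the fundamental group is finite there are only finitely many \cite[Cor.~1.5]{HK}. For infinite groups, much is known about \emph{topological} manifolds. Kwasik and Schultz \cite[Thm.~1.2]{KwS} found infinitely many in the simple homotopy type of the product of a circle and a lens space. Nagy, Nicholson and Powell \cite[Thm.~A]{NNP} found infinitely many that are homotopy equivalent but not simple homotopy equivalent. Kasprowski, Powell and Ray \cite{KPR} found arbitrarily large \emph{finite} families that are simple homotopy equivalent and $h$-cobordant but pairwise not $s$-cobordant. These constructions rest on Freedman's theory and do not provide smooth structures. Accordingly, the following questions are left open in \cite[\S1]{KPR}.
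\begin{enumerate}
\item Is there an infinite collection of closed smooth orientable $4$-manifolds that are homotopy equivalent but pairwise not homeomorphic?
\item Are there closed smooth $4$-manifolds that are simple homotopy equivalent and $h$-cobordant but not $s$-cobordant? If so, how large can such a collection be?
\end{enumerate}

There has been recent progress on neighbouring problems in the smooth category. Pairs of homotopy equivalent smooth $4$-manifolds that are not simple homotopy equivalent arise from \cite{KNV} together with work of Hambleton and \"Unl\"u cited there, and Kasprowski and Nicholson \cite{KN} give such pairs with finite fundamental group. Hofmann and Nicholson \cite{HN} construct an infinite family of stably diffeomorphic $4$-manifolds, whose members have different homotopy types. Our main result answers (1) and (2).

\begin{thmx}\label{thmA}
There are closed, connected, oriented, smooth $4$-manifolds $M_{i,j}$, for $i,j\in\mathbb N$, which are all simple homotopy equivalent and such that
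\begin{itemize}
\item[($i$)] $M_{i,j}$ and $M_{i',j'}$ are smoothly $h$-cobordant if $i=i'$, and are not topologically $h$-cobordant if $i\neq i'$,
\item[($ii$)] no two of the $M_{i,j}$ are topologically $s$-cobordant. In particular, no two are homeomorphic.
\end{itemize}
\end{thmx}

\begin{rem}
The negative statements allow cobordisms that do not respect the orientations. For fixed $i$, the family $\{M_{i,j}\}_j$ answers (2) with smooth $h$-cobordisms and with the largest possible cardinality. To our knowledge, an infinite family of this kind is new for topological $4$-manifolds too. By the $s$-cobordism theorem, the $5$-manifolds $M_{i,j}\times S^1$ with $i$ fixed are all diffeomorphic.
\end{rem}

\begin{rem}
For question (1) alone there are smaller examples. They have fundamental group $C_{18}\times F_2$, where $F_2$ is free of rank two, and Euler characteristic zero (see Remark \ref{small}).
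\end{rem}

\subsection{Twisting by $h$-cobordisms}
The idea behind part ($ii$) is taken from Mu\~noz-Ech\'aniz's proof that the mapping class group is not an $h$-cobordism invariant in high dimensions \cite{Mun}. There one attaches to a very symmetric manifold an $h$-cobordism whose torsion is \emph{moved} by the symmetries. The far end loses those symmetries, and the loss is measured by the orbit of the torsion.

We apply this to a manifold with a simple homotopy automorphism $\phi$, no non-zero power of which is induced by an $h$-cobordism, and to a torsion $\tau$ with infinite orbit under $\phi$. The ends of $h$-cobordisms with torsions $\phi^j_*\tau$ are then simple homotopy equivalent, by way of $\phi$. An $s$-cobordism between two of them would give a self-$h$-cobordism of the original manifold relating the two torsions, and we show that there are too few of these.

In dimension four, the usual construction of a smooth $h$-cobordism with prescribed torsion breaks down (see \cite{KP}). Our second result is a substitute for it. Let $D$ be the product of $[0,1]$ with the union of the handles of index at most two in the standard handle decomposition of $(S^1)^4$, and put $B:=\partial D$. Thus $\pi_1(B)=\Z^4$.

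\begin{thmx}\label{thmB}
Let $P$ be a group and $\nu\in\Wh(P)$. There is an integer $n\geq0$ with the following property. For every closed, connected, oriented, smooth $4$-manifold $X$ and every homomorphism $\iota\colon P\to\pi_1(X)$, there is a smooth $h$-cobordism $W\colon M\leadsto X\#nB$ such that $\tau(W,M)$ is the image of $\iota_*\nu$ in $\Wh(\pi_1(X\#nB))$.
\end{thmx}

The proof adapts a device of Metzler \cite{Met}, who realised torsions by $2$-complexes after taking free products with copies of $C_2\times C_4$. We use $\Z^4$ because the homology of $B$ is then accounted for by its fundamental group with coefficients in \emph{any} ring. As a result, signature invariants and torsion invariants both survive the connected sum.

Several other ingredients have precedents. Our signature invariant is a form of the higher $\rho$-invariant \cite{Wein,KwS}, and we control it by Novikov's argument for codimension one signatures \cite{Nov}. Nil groups are the source of infinite families in \cite{NNP}. Reading off the torsion of a self-equivalence from its effect on the fundamental group is in the spirit of \cite{Met,Lus,NNP2}.

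\subsection*{Structure of the paper}
Section \ref{s2} recalls what we need about torsion and $\rho$-invariants. Theorem \ref{thmB} is proved in Section \ref{s3}. In Section \ref{s4} we construct the manifolds and compute their twisted homology. Sections \ref{s5} and \ref{s6} prove parts ($i$) and ($ii$) of Theorem \ref{thmA}. Two self-contained calculations are deferred to Appendices \ref{appK} and \ref{apprho}.

\section{Notation and recollections}\label{s2}

Manifolds are compact and oriented, except for the infinite cyclic covers in Section \ref{s5}. They are smooth unless we call them topological. The cyclic group of order $m$ is written $C_m$.

\subsection{Whitehead torsion and $h$-cobordisms}
A homotopy equivalence $f\colon K\to K'$ of finite complexes has a torsion $\tau(f)\in\Wh(\pi_1K')$, and
\begin{equation}\label{comp}
\tau(g\circ f)=\tau(g)+g_*\tau(f).
\end{equation}
We use the sum and product formulae of \cite[\S23]{Coh}. The latter implies that $\Id_{S^1}\times f$ is always simple. Compact topological manifolds have preferred simple homotopy types, which for smooth manifolds are those given by triangulation \cite[Essay III]{KiS}.

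Let $W\colon M\leadsto M'$ be an $h$-cobordism between closed $4$-manifolds, and write $h^W\colon M\to M'$ for the homotopy equivalence it induces. If $W$ is a topological $s$-cobordism, then $h^W$ is simple. If $W$ is smooth and we identify the three fundamental groups, the duality formula \cite[\S10]{Mil} gives
\begin{equation}\label{dual}
\tau(h^W)=\tau(W,M)-\overline{\tau(W,M)}.
\end{equation}
Here the bar is induced by conjugate transposition with respect to $g\mapsto g^{-1}$.

\subsection{Lens spaces and $\rho$-invariants}
For $r,s$ prime to $m$, let $L(m;r,s)$ be the quotient of $S^3\subset\C^2$ by the action of $C_m=\langle x\rangle$ given by
\[
x\cdot(z_1,z_2)=(\zeta^rz_1,\zeta^sz_2),\qquad \zeta=e^{2\pi\sqrt{-1}/m}.
\]
We regard $x$ as a preferred generator of the fundamental group. If there is a map $L(m;r,s)\to L(m;r',s')$ of degree one that preserves $x$, then it is a homotopy equivalence and $rs\equiv r's'\pmod m$ \cite[\S29]{Coh}. The \emph{core} $\{z_2=0\}$ of $L(m;1,s)$ represents $x$. The manifold $L(m;1,1)$ is a principal circle bundle over $S^2$ with Euler number $\pm m$, and its core is a fibre.

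Let $Z$ be a topological $4$-manifold with a map to $BC_m$. For a character $\chi$ of $C_m$, let $\sign_\chi(Z)$ be the signature of the Hermitian intersection form on $H_2(Z;\C_\chi)$, and put
\[
\sign(g,Z):=\sum_\chi\chi(g)\sign_\chi(Z),\qquad g\in C_m\setminus\{1\}.
\]
This vanishes if $Z$ is closed \cite[\S14B]{Wall}. Every closed $3$-manifold $Y$ over $BC_m$ has a non-zero multiple that bounds. Hence there are unique functions $\rho(Y)\colon C_m\setminus\{1\}\to\C$, additive in $Y$ and changing sign with the orientation, such that
\begin{equation}\label{rhodef}
\rho(\partial Z)(g)=\sign(g,Z).
\end{equation}
For lens spaces one has \cite[Prop.~2.12]{APS}
\begin{equation}\label{rholens}
\rho(L(m;r,s))(x^i)=\varepsilon\cot(\pi ri/m)\cot(\pi si/m),
\end{equation}
where $\varepsilon=\pm1$ depends only on orientation conventions. If we pass to a quotient of $C_m$, the new value of $\rho$ at an element $g\neq1$ is the average of the old values at the lifts of $g$. Indeed, averaging removes exactly the characters that do not factor through the quotient.

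\section{Smooth $h$-cobordisms with prescribed torsion}\label{s3}

We first realise the torsion using cells of dimension at most two, and then thicken. Let $\Sigma$ be the $2$-skeleton of $(S^1)^4$. It is a spine of $D$, and it is the complex of the presentation of $\Z^4$ with four generators and six commutators.

\begin{lem}\label{cells}
Let $P$ be a group and $\nu\in\Wh(P)$. There is an $n\geq0$ with the following property. For every finite connected complex $X$ and every $\iota\colon P\to\pi_1(X)$, there are a complex $K'$, obtained from $X$ by attaching finitely many $1$- and $2$-cells, and a homotopy equivalence
\[
g\colon K'\longrightarrow K:=X\vee\textstyle\bigvee_n\Sigma
\]
which is the identity on $X$ and has torsion the image of $\iota_*\nu$.
\end{lem}

\begin{proof}
Let $A\in GL_k(\Z P)$ represent $\nu$. Let $E$ be the kernel of the retraction $P*F(y_1,\dots,y_k)\to P$ that kills the $y_i$. It is freely generated by the $P$-conjugates of the $y_i$, so its abelianisation is the free $\Z P$-module on $y_1,\dots,y_k$. Choose $r_i\in E$ with class $\sum_jA_{ij}y_j$. These classes generate the module, because $A$ is invertible. Therefore each $y_i$ is a product of conjugates of the $r_j^{\pm1}$ and of commutators of elements of $E$. Fix such expressions, and let $[u_1,w_1],\dots,[u_n,w_n]$ be the commutators that occur. Nothing so far depends on $X$ or $\iota$.

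Using $\iota$, write the $r_i$, $u_s$ and $w_s$ as products of loops $\gamma y_j^{\pm1}\gamma^{-1}$ with $\gamma$ in the $1$-skeleton of $X$. Form $K'$ from $X$ by adding circles $y_i$ and $a_s,b_s,c_s,d_s$, and then $2$-cells along the $r_i$ and along
\[
[a_s,b_s]u_s^{-1},\quad[c_s,d_s]w_s^{-1},\quad[a_s,c_s],\quad[a_s,d_s],\quad[b_s,c_s],\quad[b_s,d_s]\qquad(1\leq s\leq n).
\]
In $\pi_1(K')$ the subgroups $\langle a_s,b_s\rangle$ and $\langle c_s,d_s\rangle$ commute, and they contain $u_s$ and $w_s$ respectively. So $[u_s,w_s]=1$ for all $s$. It follows that all $y_i=1$, and then that $u_s=w_s=1$. Thus $\pi_1(K')$ is the free product $\Pi$ of $\pi_1(X)$ and $n$ copies of $\Z^4$.

Let $g$ be the identity on $X$ and on the circles $a_s,b_s,c_s,d_s$, and let it collapse the circles $y_i$. The loops $r_i,u_s,w_s$ become null-homotopic loops in $X$. So $g$ extends by sending the cells $r_i$ into $X$ and, modulo $X$, each other $2$-cell onto the corresponding cell of $K$. It is an isomorphism on $\pi_1$. The chain map
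\[
C_*(K',X;\Z\Pi)\longrightarrow C_*(K,X;\Z\Pi)
\]
kills the basis elements $y_i$ and $r_i$ and is a bijection on the remaining ones. Its kernel is the based complex $\Z\Pi^k\to\Z\Pi^k$, in degrees two and one, with matrix $\iota(A)$. Hence $g$ is a homotopy equivalence with torsion $\pm\iota_*\nu$. The sign depends only on conventions, and if it is negative we start from $A^{-1}$ instead.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Take $n$ and $g\colon K'\to K$ from Lemma \ref{cells}. Let $\Omega$ be the boundary connected sum of $X\times[0,1]$ with $n$ copies of $D$, formed along $X\times\{1\}$. Its upper boundary is $X\#nB$, and it is simple homotopy equivalent to $K$ relative to $X$.

Regard $g$ as a map to $\Omega$. Starting from $X\times[0,\frac12]$, embed the $1$-cells of $K'\setminus X$ in the complement and thicken them to $1$-handles. Since $1+2<5$, the $2$-cells can be pushed off what has been built so far, with their boundaries on its upper boundary. Since $2+2<5$, they can then be made disjoint and properly embedded. Thicken them to $2$-handles. We obtain a smooth codimension zero submanifold $\Omega'\subset\Omega$ whose inclusion corresponds to $g$ under simple equivalences $\Omega'\simeq K'$ and $\Omega\simeq K$.

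Let $M$ be the upper boundary of $\Omega'$, and let $W$ be the closure of $\Omega\setminus\Omega'$. Turn the handles upside down. Then each of the inclusions $M\subset\Omega'$, $W\subset\Omega$ and $X\#nB\subset\Omega$ is, up to collars, an attachment of handles of index at least three. So all these spaces have the same fundamental group $\Pi$. By excision $H_*(W,M;\Z\Pi)=H_*(\Omega,\Omega';\Z\Pi)=0$, and by duality $H_*(W,X\#nB;\Z\Pi)=0$. Hence $W$ is an $h$-cobordism, and $\tau(W,M)=\tau(\Omega,\Omega')=\tau(g)$.
\end{proof}

\section{The candidates}\label{s4}

\subsection{Sums along circles}
A \emph{marking} of a lens space is an embedding of $S^1\times D^2$ whose central circle represents $x$. We mark $L(m;1,1)$ by a trivialisation of the circle bundle near the core.

Multiplying a marking of $L$ by an arc gives an embedding of $S^1\times D^3$ in $S^1\times L$. For marked lens spaces $L$ and $L'$, let $T(L,L')$ be the oriented $5$-manifold obtained from
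\[
\big((S^1\times L)\sqcup(S^1\times L')\big)\times[0,1]
\]
by attaching $S^1\times D^3\times[0,1]$ along these two copies of $S^1\times D^3$ in the upper boundary. The gluing preserves the $S^1$-coordinate, and reflects $D^3$ at one end. Let $X(L,L')$ be the new upper boundary. Then
\begin{equation}\label{Ttype}
T(L,L')\simeq(S^1\times L)\cup_{S^1}(S^1\times L'),
\end{equation}
where the common circle represents $x$ on both sides. The inclusion $X(L,L')\subset T(L,L')$ is an isomorphism on $\pi_1$, as the dual handles have index three and four. If $\pi_1(L)$ and $\pi_1(L')$ have orders $m$ and $m'$, this group is $C_{\gcd(m,m')}\times F_2$. The first factor is generated by $x$, and the second by the two product circles.

\begin{lem}\label{lensmap}
If $rs\equiv1\pmod m$, there is a homotopy equivalence $f\colon L(m;r,s)\to L(m;1,1)$ which preserves $x$ and is an orientation-preserving diffeomorphism over a neighbourhood of the core.
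\end{lem}

\begin{proof}
Let $J\subset L(m;r,s)$ be a knot representing $x$, with exterior $E$. As $J$ generates the first homology, $H_1(E,\partial E)=0$ and $H_1(E)\cong\Z$. Identify $\partial E$ with $S^1\times\partial D^2$ so that $\partial D^2$ generates the kernel of $H_1(\partial E)\to H_1(E)$. The first coordinate extends over $E$ by this choice, and the second extends to a map to $D^2$. We get a map $E\to S^1\times D^2$ which is an isomorphism on $H_1$, and we may assume that it sends the interior to the interior.

Extend it by the identity on the tubular neighbourhood of $J$. The result is a map of degree one from $L(m;r,s)$ to a union of two solid tori, and it is an isomorphism on $H_1$. The target is orientation-preservingly diffeomorphic to some $L(m;1,q)$, with $J$ corresponding to the core. By Section \ref{s2} the map is a homotopy equivalence and $q\equiv rs\equiv1\pmod m$.
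\end{proof}

From now on $\ell$ denotes a positive multiple of $3$, and
\[
L:=L(18;1,1),\qquad L_\ell:=L(18\ell;1+6\ell,1-6\ell).
\]
Since $(1+6\ell)(1-6\ell)\equiv1\pmod{18\ell}$, Lemma \ref{lensmap} gives a map $f_\ell\colon L_\ell\to L(18\ell;1,1)$. We mark $L_\ell$ by pulling back along $f_\ell$, and set
\[
T_\ell:=T(L,L_\ell),\qquad X_\ell:=X(L,L_\ell).
\]

We compare these manifolds with a fixed one. Let $Y:=(S^1\times S^2)\#(S^1\times S^2)$, and let $e_1,e_2$ be a basis of $H_1(Y)=\Z^2$. Let $X$ be the principal circle bundle over $Y$ whose Euler class is Poincar\'e dual to $18e_1$, and write $x\in\pi_1(X)$ for the fibre. Handle slides realise every element of $SL_2(\Z)$ by an orientation-preserving diffeomorphism of $Y$.

\begin{lem}\label{Fl}
There is a simple homotopy equivalence $F_\ell\colon X_\ell\to X$ of degree one which preserves $x$. For each $n$ it extends, by the identity on the new summands, to a simple homotopy equivalence $X_\ell\#nB\to X\#nB$.
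\end{lem}

\begin{proof}
The circle actions on the two summands make $X':=X(L,L(18\ell;1,1))$ a principal circle bundle over $Y$. Its Euler class takes the values $\pm18$ and $\pm18\ell$ on the two spheres, so it is $18$ times a primitive class. As $SL_2(\Z)$ acts transitively on primitive vectors, $X'$ is diffeomorphic to $X$, preserving the orientation and the fibre.

The simple equivalence $\Id_{S^1}\times f_\ell$ is a diffeomorphism over $S^1\times D^3$. Its restriction to the exteriors of $S^1\times D^3$ is an isomorphism on $\pi_1$. By Mayer--Vietoris it is also an isomorphism on the homology of universal covers. So the restriction is a homotopy equivalence, and it is simple by the sum formula. Glue it to the identity on the rest of $X_\ell$, or of $X_\ell\#nB$, with the connected sums formed in the first summand. The sum formula shows that the resulting map to $X'$, or to $X'\#nB$, is a simple homotopy equivalence.
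\end{proof}

We use $F_\ell$ to identify $\pi_1(X_\ell)$ with $G:=\pi_1(X)\cong C_{18}\times F_2$. Put
\[
H:=H_1(X)\cong C_{18}\times\Z^2,\qquad\text{so that}\qquad H/\langle x\rangle=H_1(Y)=\Z^2.
\]
The product circles of $S^1\times L$ and $S^1\times L_\ell$ give a basis of this $\Z^2$, which we denote by $a_\ell,b_\ell$.

\subsection{The twisted manifolds}
Choose an orientation-preserving diffeomorphism of $Y$ acting by $e_1\mapsto e_1$ and $e_2\mapsto e_2+e_1$. It preserves the Euler class, so it lifts to a bundle automorphism $\phi$ of $X$. After an isotopy, $\phi$ is the identity on a disc containing the basepoint, and $\phi_*x=x$. Choose $v_0\in G$ lying over $e_2$, and put $v_j:=\phi_*^j(v_0)$ for $j\geq0$. The image of $v_j$ in $\Z^2$ is $e_2+je_1$.

Let $P:=C_9\times\Z$, with generators $z$ and $t$, and let $\nu\in\Wh(P)$ be the element of Proposition \ref{nil}. Fix an integer $n$ as in Theorem \ref{thmB} for this $\nu$, and write
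\[
N_\ell:=X_\ell\#nB,\qquad\Pi:=\pi_1(N_\ell)=G*A_1*\dots*A_n,\qquad A_s\cong\Z^4.
\]
As $x$ is central in $G$, there are homomorphisms $\iota_j\colon P\to G$ with $z\mapsto x^2$ and $t\mapsto v_j$. Let $\tau_j\in\Wh(\Pi)$ be the image of $(\iota_j)_*\nu$, and put $\eta_j:=\tau_j-\overline{\tau_j}$.

\begin{defn}
Let $W_{\ell,j}\colon M(\ell,j)\leadsto N_\ell$ be a smooth $h$-cobordism with torsion $\tau_j$, as provided by Theorem \ref{thmB}. Write $h_{\ell,j}\colon M(\ell,j)\to N_\ell$ for the induced homotopy equivalence.
\end{defn}

We use $h_{\ell,j}$ to orient $M(\ell,j)$ and to identify its fundamental group with $\Pi$. By \eqref{dual}, $\tau(h_{\ell,j})=\eta_j$.

\begin{prop}\label{simple}
The manifolds $M(\ell,j)$ are all simple homotopy equivalent. For fixed $\ell$ they are smoothly $h$-cobordant.
\end{prop}

\begin{proof}
The second statement holds by construction. Let $k_{\ell,j}\colon M(\ell,j)\to X\#nB$ be the composite of $h_{\ell,j}$ with the equivalence of Lemma \ref{Fl}. Its torsion is $\eta_j$. Extend $\phi$ by the identity to $X\#nB$. Since $\phi_*\circ\iota_j=\iota_{j+1}$, we have $\phi_*\eta_j=\eta_{j+1}$. So $\phi^{j'-j}\circ k_{\ell,j}$ and $k_{\ell',j'}$ have the same torsion, and $k_{\ell',j'}^{-1}\circ\phi^{j'-j}\circ k_{\ell,j}$ is simple by \eqref{comp}.
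\end{proof}

\subsection{A general strategy}\label{strategy}
The factors $G,A_1,\dots,A_n$ of $\Pi$ are freely indecomposable and not infinite cyclic. By the Kurosh subgroup theorem, an automorphism $\alpha$ of $\Pi$ takes $G$ onto a conjugate of $G$ and permutes the conjugacy classes of the $A_s$. It therefore induces an automorphism $\overline\alpha$ of the quotient $H$ of $\Pi$. Inner automorphisms induce the identity.

Let $V$ be a topological $h$-cobordism between two of the manifolds $N_\ell$ or $M(\ell,j)$. Then $h^V$ induces an automorphism $\alpha_V$ of $\Pi$, defined up to conjugation. The \emph{type} of $V$ is the element
\[
(\deg h^V,\ \overline\alpha_V\bmod18)\ \in\ \Theta:=\{\pm1\}\times\mathrm{Aut}(H/18H).
\]
We call $V$ \emph{neat} if its type is trivial.

\begin{lem}\label{pigeon}
Suppose that more than $|\Theta|$ of these manifolds lie in one topological $h$-cobordism (resp.\ $s$-cobordism) class. Then two of them, with different indices, are joined by a neat topological $h$-cobordism (resp.\ $s$-cobordism).
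\end{lem}

\begin{proof}
Join one of the manifolds to each of them, including itself. Two of these cobordisms have the same type. Types multiply under composition and are inverted by reversal, so the reverse of the first followed by the second is neat.
\end{proof}

As $\Theta$ is finite, it will suffice to rule out neat cobordisms. We do this with two different systems of coefficients, and the next lemma covers both. Let $\widehat T_\ell$ be the boundary connected sum of $T_\ell$ with $n$ copies of $D$, formed along $X_\ell$. It is a cobordism from $(S^1\times L)\sqcup(S^1\times L_\ell)$ to $N_\ell$, and $N_\ell\subset\widehat T_\ell$ is an isomorphism on $\pi_1$.

\begin{lem}\label{homology}
Let $\Lambda$ be a commutative ring and $\omega\colon H\to\Lambda^\times$ a homomorphism such that $\omega(x)-1$ is a unit. Regard $\Lambda$ as a local system by way of $\Pi\to H$.
\begin{itemize}
\item[(a)] The manifolds $L$, $L_\ell$, $S^1\times L$ and $S^1\times L_\ell$ are $\Lambda$-acyclic.
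\item[(b)] For $i\geq1$ the inclusions give $H_i(\Pi;\Lambda)\cong\bigoplus_sH_i(A_s;\Z)\otimes\Lambda$, and likewise in cohomology. The map $H_i(\widehat T_\ell;\Lambda)\to H_i(\Pi;\Lambda)$ is an isomorphism for $i\leq2$.
\item[(c)] Let $c\colon N_\ell\to B\Pi$ be the classifying map. Then $H_0(N_\ell;\Lambda)=H_4(N_\ell;\Lambda)=0$, the maps
\[
c_*\colon H_1(N_\ell;\Lambda)\to H_1(\Pi;\Lambda),\qquad\PD\circ c^*\colon H^1(\Pi;\Lambda)\to H_3(N_\ell;\Lambda)
\]
are isomorphisms, and the following sequence is exact:
\[
0\longrightarrow H^2(\Pi;\Lambda)\xrightarrow{\PD\circ c^*}H_2(N_\ell;\Lambda)\xrightarrow{\ c_*\ }H_2(\Pi;\Lambda)\longrightarrow0.
\]
\end{itemize}
\end{lem}

\begin{proof}
If $y$ generates $\langle x\rangle$, then $\omega(y)-1$ divides $\omega(x)-1$ and so is a unit. The norm element therefore maps to zero in $\Lambda$. The standard cell structures now show that the lens spaces, $BC_{18}$ and the circle representing $x$ are acyclic, in both homology and cohomology. The same follows for their products with other complexes. This gives (a) and the acyclicity of $BG$. By \eqref{Ttype}, $T_\ell$ is acyclic too.

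We have $\widehat T_\ell\simeq T_\ell\vee\bigvee_n\Sigma$ and $B\Pi\simeq BG\vee\bigvee_n(S^1)^4$. Their (co)homology is thus the reduced (co)homology of $\bigvee_n\Sigma$ and of $\bigvee_n(S^1)^4$, with constant coefficients. The cellular differentials of $(S^1)^4$ vanish, which gives (b). It also shows that $\widehat T_\ell$ has (co)homology only in degrees one and two, where it agrees with that of $\Pi$.

The lower boundary of $\widehat T_\ell$ is acyclic, so duality gives $H_i(\widehat T_\ell,N_\ell;\Lambda)\cong H^{5-i}(\widehat T_\ell;\Lambda)$. Up to sign, the boundary map to $H_{i-1}(N_\ell;\Lambda)$ becomes restriction followed by $\PD$. Part (c) is now the long exact sequence of the pair.
\end{proof}

\section{Proof of Theorem \ref{thmA}($i$)}\label{s5}

The aim of this section is the following rigidity statement, which is used in both parts of Theorem \ref{thmA}.

\begin{prop}\label{rigid}
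If $V\colon N_\ell\leadsto N_{\ell'}$ is a neat topological $h$-cobordism, then $\ell=\ell'$ and $\overline\alpha_V$ is the identity of $H$.
\end{prop}

We will extend $V$ to a cobordism between products of circles and lens spaces, and cut it along a hypersurface. The twisted signatures of the hypersurface are handled by a version of Novikov's argument \cite{Nov}.

\begin{lem}\label{novikov}
Let $U$ be a topological $5$-manifold with a unitary local system $\C_\chi$ of rank one. Let $p\colon U\to S^1$ be transverse to $1$, with $Z:=p^{-1}(1)$, and let $\overline U$ be the pullback of the cover $\R\to S^1$. Suppose that
\begin{itemize}
\item $\partial Z$, and the result of cutting $\partial U$ along $\partial Z$, are $\C_\chi$-acyclic,
\item $H_2(\overline U;\C_\chi)$ is free over $\C[t^{\pm1}]$, where $t$ is the deck transformation.
\end{itemize}
Then $\sign_\chi(Z)=0$.
\end{lem}

\begin{proof}
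All homology has coefficients in $\C_\chi$. For $J\subset\R$ let $U_J\subset\overline U$ be its preimage, and identify $Z$ with $U_{\{0\}}$. As $\partial Z$ is acyclic, the intersection form $\lambda$ on $Q:=H_2(Z)$ is non-degenerate. For an integer $k>0$, the first hypothesis gives $H_2(\partial U_{[0,k]})=Q\oplus Q$, with form $(-\lambda)\oplus\lambda$. By duality, the kernel $\mathcal L_k$ of the map from this space to $H_2(U_{[0,k]})$ is its own orthogonal complement. Hence
\[
Q_k:=\{q\in Q:(q,0)\in\mathcal L_k\}
\]
is isotropic, and $Q_k^\perp$ is the projection of $\mathcal L_k$ to the first summand. The $Q_k$ increase with $k$, so for large $k$ they equal $Q_+:=\ker(Q\to H_2(U_{[0,\infty)}))$. In the same way, $Q_-:=\ker(Q\to H_2(U_{(-\infty,0]}))$ is isotropic.

Let $I$ be the image of $Q$ in $H_2(\overline U)$, and let $q\in Q_+^\perp$. For all large $k$, the class $q$ is homologous to a class on $U_{\{k\}}$, so its image lies in $I\cap t^kI$. This intersection is zero for large $k$, because $I$ is a finite-dimensional subspace of a free $\C[t^{\pm1}]$-module. So $q$ dies in $\overline U$, and Mayer--Vietoris gives $q=q_++q_-$ with $q_\pm\in Q_\pm$. Both $q$ and $q_+$ are orthogonal to $q_+$, whence $\lambda(q,q)=\lambda(q_-,q_-)=0$. Thus $\lambda$ vanishes on $Q_+^\perp$. It follows that $Q_+=Q_+^\perp$, and the signature is zero.
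\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
Write $\overline\alpha:=\overline\alpha_V$, and form the oriented topological manifold
\[
U:=\widehat T_\ell\cup V\cup-\widehat T_{\ell'}.
\]
Each of the three pieces has the same fundamental group as $U$. We identify this group with $\Pi$ using the third piece, so that on the first piece the map to $H$ is the standard one followed by $\overline\alpha$. Choose a retraction $\kappa\colon H\to\langle x\rangle=C_{18}$, and use it to map $U$ to $BC_{18}$. As $V$ is neat, $\kappa\circ\overline\alpha=\kappa$. So on each of the four lens space factors in $\partial U$, the preferred generator maps to $x$.

Let $\xi\colon H\to\Z$ be any homomorphism; it factors through $\Z^2$. Represent it by a map $p\colon U\to S^1$ which, on each boundary component, is the projection to the product circle followed by a covering map or by a constant different from $1$. By topological transversality \cite[\S9.5]{FQ} we can make $p$ transverse to $1$ without changing it on $\partial U$. Up to an overall sign, $Z:=p^{-1}(1)$ has oriented boundary
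\begin{equation}\label{bdry}
\partial Z=\xi(a_{\ell'})\,L\ \sqcup\ \xi(b_{\ell'})\,L_{\ell'}\ \sqcup\ -\xi(\overline\alpha a_\ell)\,L\ \sqcup\ -\xi(\overline\alpha b_\ell)\,L_\ell .
\end{equation}

Let $\chi$ be a non-trivial character of $C_{18}$. Put $\Lambda:=\C[t^{\pm1}]$ and $\omega(h):=\chi(\kappa(h))\,t^{\xi(h)}$, so that $H_*(\overline U;\C_\chi)=H_*(U;\Lambda)$. Lemma \ref{homology} applies to both $\omega$ and $\omega\circ\overline\alpha$. Consider the Mayer--Vietoris sequence of $\widehat T_\ell\cup V$ and $V\cup-\widehat T_{\ell'}$. In degrees at most two, the homology of each of these maps isomorphically to that of $\Pi$. The homology of their intersection $V$ maps isomorphically to that of $\Pi$ in degree one, and surjectively in degree two. It follows that $H_2(U;\Lambda)\cong H_2(\Pi;\Lambda)$, which is free. The first hypothesis of Lemma \ref{novikov} holds by Lemma \ref{homology}(a), applied with coefficients $\C_\chi$. So $\sign_\chi(Z)=0$.

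This holds for every non-trivial $\chi$, so by \eqref{rhodef} the function $\rho(\partial Z)$ is constant. For $1\leq k\leq17$, put $\sigma(k):=\csc^2(\pi k/18)$, and let $\sigma'(k)$ equal $\sigma(k)$ if $3\mid k$ and $0$ otherwise. By \eqref{bdry} and Proposition \ref{rhocalc}, the function
\[
\xi(a_{\ell'}-\overline\alpha a_\ell)\cdot\sigma+\xi(\ell'b_{\ell'}-\ell\,\overline\alpha b_\ell)\cdot\sigma'
\]
is constant. Comparing $k=1$ with $k=2$ shows that the first coefficient is zero. Comparing $k=1$ with $k=3$ then shows that the second is zero. As $\xi$ was arbitrary,
\[
\overline\alpha a_\ell=a_{\ell'}\qquad\text{and}\qquad\ell\,\overline\alpha b_\ell=\ell'b_{\ell'}\qquad\text{in }\Z^2.
\]
Both $\overline\alpha b_\ell$ and $b_{\ell'}$ are primitive, so $\ell=\ell'$ and $\overline\alpha$ induces the identity of $\Z^2$. It also induces the identity of $H/18H$. Since $H$ embeds in $(H/18H)\times\Z^2$, we conclude that $\overline\alpha=\Id$.
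\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}($i$)]
By Lemma \ref{pigeon} and Proposition \ref{rigid}, a topological $h$-cobordism class contains $N_\ell$ for at most $|\Theta|$ values of $\ell$. So there is a sequence $\ell_1<\ell_2<\cdots$ such that no two of the $N_{\ell_i}$ are topologically $h$-cobordant. We will choose the $M_{i,j}$ from among the manifolds $M(\ell_i,j')$ with $j'\geq0$. By Proposition \ref{simple}, any such choice consists of simple homotopy equivalent manifolds and satisfies ($i$).
\end{proof}

\begin{rem}\label{small}
The value of $n$ played no role in Section \ref{strategy} or in this section. Taking $n=0$ shows that infinitely many of the $X_\ell$ are pairwise not topologically $h$-cobordant, although all are simple homotopy equivalent to the circle bundle $X$.
\end{rem}

\section{Proof of Theorem \ref{thmA}($ii$)}\label{s6}

It remains to separate the $M(\ell,j)$ for fixed $\ell$. We now take coefficients in
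\[
\Lambda:=\Z[\tfrac12][H]/(x^9+1).
\]
In this ring $x-1$ divides $x^9-1=-2$, so it is a unit and Lemma \ref{homology} applies. Let
\[
\theta\colon\Wh(\Pi)\longrightarrow K_1(\Lambda)/\pm H
\]
be the homomorphism induced by $\Pi\to H$.

\begin{prop}\label{selfeq}
Let $f$ be a homotopy automorphism of $N_\ell$ of degree one, inducing $\alpha$ on $\Pi$. If $\overline\alpha=\Id$, then $\theta(\tau(f))=0$.
\end{prop}

\begin{proof}
As $\overline\alpha=\Id$, the map $f$ induces a $\Lambda$-linear chain equivalence from $C_*(N_\ell;\Lambda)$ to itself, whose torsion represents $\theta(\tau(f))$. By Lemma \ref{homology}, the homology of this complex is finitely generated and free, so the complex is chain equivalent to its homology. The torsion of a self-equivalence is unchanged by conjugating with a chain equivalence. Hence $\theta(\tau(f))$ is the alternating sum of the classes of the automorphisms $f_*$ of $H_i(N_\ell;\Lambda)$.

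We have $c\circ f\simeq B\alpha\circ c$, and $f_*\circ\PD\circ f^*=\PD$ because $f$ has degree one. By Lemma \ref{homology}(c), the alternating sum is therefore a signed sum of the classes of $\alpha_*$ on $H_i(\Pi;\Lambda)$ and of $\alpha^*$ on $H^i(\Pi;\Lambda)$, for $i=1,2$.

The restriction of $\alpha$ to $A_s$ is an isomorphism onto some $A_{s'}$, followed by conjugation by an element of $\Pi$. Such a conjugation acts on (co)homology as multiplication by an element of $H$. In the decompositions of Lemma \ref{homology}(b), each of the four automorphisms thus permutes the summands, and each block is an invertible integer matrix times an element of $H$. Its class in $K_1(\Lambda)$ lies in $\pm H$.
\end{proof}

\begin{prop}\label{noscob}
If there is a neat topological $s$-cobordism $V\colon M(\ell,j)\leadsto M(\ell,j')$, then $j=j'$.
\end{prop}

\begin{proof}
The reverse of $W_{\ell,j}$, followed by $V$ and then by $W_{\ell,j'}$, is a neat topological $h$-cobordism from $N_\ell$ to itself. It induces the homotopy automorphism
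\[
f:=h_{\ell,j'}\circ h^V\circ h_{\ell,j}^{-1}.
\]
Let $\alpha$ be the effect of $f$ on $\Pi$. By Proposition \ref{rigid}, $\overline\alpha=\Id$, and so $\theta\circ\alpha_*=\theta$. As $h^V$ is simple, \eqref{comp} gives $\tau(f)=\eta_{j'}-\alpha_*\eta_j$. Proposition \ref{selfeq} now yields $\theta(\eta_j)=\theta(\eta_{j'})$.

In the notation of Appendix \ref{appK}, $\theta(\eta_j)=\eta(v_j)$, where $v_j$ is regarded as an element of $H$. If $j\neq j'$, the vectors $e_2+je_1$ and $e_2+j'e_1$ are primitive and linearly independent, and Proposition \ref{nil} gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}($ii$)]
Fix $i$. By Lemma \ref{pigeon} and Proposition \ref{noscob}, a topological $s$-cobordism class contains $M(\ell_i,j)$ for at most $|\Theta|$ values of $j$. So infinitely many of these manifolds are pairwise not topologically $s$-cobordant, and we call them $M_{i,1},M_{i,2},\dots$. Manifolds with different values of $i$ are not even $h$-cobordant. Finally, homeomorphic manifolds are topologically $s$-cobordant, so no two of the $M_{i,j}$ are homeomorphic.
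\end{proof}

\appendix

\section{A computation with Nil groups}\label{appK}

For a ring $S$, let $NK_1(S)$ be the kernel of the map $K_1(S[t])\to K_1(S)$ given by $t\mapsto0$. We use three known results.
\begin{enumerate}
\item There is a natural decomposition
\[
K_1(S[t^{\pm1}])=K_1(S)\oplus K_0(S)\oplus NK_1^+(S)\oplus NK_1^-(S),
\]
where $NK_1^\pm(S)$ are the copies of $NK_1(S)$ coming from $S[t]$ and $S[t^{-1}]$. The unit $t$ lies in the summand $K_0(S)$. If $S$ is regular, then $NK_1(S)=0$ \cite[Ch.~XII]{Bass}.
\item If $m$ is not square-free, then $NK_1(\Z[C_m])\neq0$. See \cite[\S1.4]{NNP}, where this is recorded as a consequence of work of Bass--Murthy, Martin and Weibel.
\item If $S$ has no $\Z$-torsion and $p$ is a prime, then the natural map $NK_1(S)[\frac1p]\to NK_1(S[\frac1p])$ is an isomorphism \cite{Weib}.
\end{enumerate}

Recall that $P=C_9\times\Z$ has generators $z$ and $t$, that $H\cong C_{18}\times\Z^2$ has torsion subgroup $\langle x\rangle$, and that $\Lambda=\Z[\frac12][H]/(x^9+1)$. Given $\nu\in\Wh(P)$ and $v\in H$, let $\eta(v)\in K_1(\Lambda)/\pm H$ be the image of $\nu-\overline\nu$ under $z\mapsto x^2$, $t\mapsto v$.

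\begin{prop}\label{nil}
There is a $\nu\in\Wh(P)$ such that $\eta(v)\neq\eta(v')$ whenever the images of $v$ and $v'$ in $\Z^2$ are primitive and linearly independent.
\end{prop}

\begin{proof}
Put $R:=\Z[\frac12][x]/(x^9+1)$. The assignment $z\mapsto x^2$ is an isomorphism $\Z[\frac12][C_9]\to R$, with inverse $x\mapsto-z^5$. The ring $\Z[\frac13][C_9]$ is regular, so by (1) and (3) every element of $NK_1(\Z[C_9])$ has order a power of $3$. By (3) again, $NK_1(\Z[C_9])\to NK_1(R)$ is injective. By (2), there is thus an invertible matrix $A(t)$ over $\Z[C_9][t]$, with $A(0)$ the identity, whose class $\nu_R\in NK_1(R)$ is non-zero. Let $\nu\in\Wh(P)$ be the class of $A(t)$. Then $\overline\nu$ is represented by an invertible matrix over $\Z[C_9][t^{-1}]$ that is the identity modulo $t^{-1}$.

Given $v$ and $v'$, choose $u\in H$ such that $H=\langle x\rangle\times\langle v\rangle\times\langle u\rangle$ and $v'=x^av^bu^q$ with $q>0$. Then $\Lambda=S[u^{\pm1}]$, where $S:=R[v^{\pm1}]$. Apply (1) first to $u$ and then to $v$, and let
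\[
\mathrm{pr}\colon K_1(\Lambda)\longrightarrow K_1(S)\longrightarrow NK_1^+(R)
\]
be the composite of the two projections. It vanishes on $\pm H$.

Under $t\mapsto v'$, the matrices representing $\nu$ and $\overline\nu$ give elements of $NK_1^+(S)$ and $NK_1^-(S)$, so $\mathrm{pr}(\eta(v'))=0$. Under $t\mapsto v$, they give elements of $K_1(S)$, namely $\nu_R\in NK_1^+(R)$ and an element of $NK_1^-(R)$. So $\mathrm{pr}(\eta(v))=\nu_R\neq0$.
\end{proof}

\section{A computation of $\rho$-invariants}\label{apprho}

\begin{prop}\label{rhocalc}
Let $\ell$ be a positive multiple of $3$. Map $L$ and $L_\ell$ to $BC_{18}$ by sending the preferred generators to $x$. For $1\leq k\leq17$,
\[
\varepsilon\rho(L)(x^k)=\csc^2\frac{\pi k}{18}-1,\qquad
\varepsilon\rho(L_\ell)(x^k)=
\begin{cases}
\ell\csc^2\dfrac{\pi k}{18}-1&\text{if }3\mid k,\\[4pt]
-1&\text{otherwise.}
\end{cases}
\]
\end{prop}

\begin{proof}
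The first formula is \eqref{rholens}. For the second, the lifts of $x^k$ to $C_{18\ell}$ are the $x^{k+18i}$ with $0\leq i<\ell$. Put $\beta_i:=\frac{\pi k}{18\ell}+\frac{\pi i}{\ell}$ and $\delta:=\frac{\pi k}{3}$. As the cotangent has period $\pi$, averaging \eqref{rholens} over the lifts gives
\[
\varepsilon\rho(L_\ell)(x^k)=\frac1\ell\sum_{i=0}^{\ell-1}\cot(\beta_i+\delta)\cot(\beta_i-\delta).
\]
We use the multiplication formula for the cotangent and its derivative:
\[
\sum_{i=0}^{\ell-1}\cot\Big(\beta+\frac{\pi i}{\ell}\Big)=\ell\cot(\ell\beta),\qquad
\sum_{i=0}^{\ell-1}\csc^2\Big(\beta+\frac{\pi i}{\ell}\Big)=\ell^2\csc^2(\ell\beta).
\]
If $3\mid k$, then $\delta\in\pi\Z$. The summands are then $\csc^2\beta_i-1$, and the second identity gives the result. If $3\nmid k$, then
\[
\cot(\beta_i+\delta)\cot(\beta_i-\delta)=-1+\cot(2\delta)\big(\cot(\beta_i-\delta)-\cot(\beta_i+\delta)\big).
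\]
By the first identity, the average of $\cot(\beta_i\pm\delta)$ is $\cot(\frac{\pi k}{18}\pm\ell\delta)$. This does not depend on the sign, because $3\mid\ell$ gives $\ell\delta\in\pi\Z$. The average of the products is therefore $-1$.
\end{proof}

\begin{thebibliography}{NNP24}

\bibitem[APS75]{APS} M.~F. Atiyah, V.~K. Patodi and I.~M. Singer, \emph{Spectral asymmetry and Riemannian geometry. II}, Math. Proc. Cambridge Philos. Soc. \textbf{78} (1975).

\bibitem[Bas68]{Bass} H.~Bass, \emph{Algebraic $K$-theory}, Benjamin, 1968.

\bibitem[Coh73]{Coh} M.~M. Cohen, \emph{A course in simple-homotopy theory}, Graduate Texts in Mathematics 10, Springer, 1973.

\bibitem[Fre82]{Fre} M.~H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982).

\bibitem[FQ90]{FQ} M.~H. Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

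\bibitem[HK88]{HK} I.~Hambleton and M.~Kreck, \emph{On the classification of topological $4$-manifolds with finite fundamental group}, Math. Ann. \textbf{280} (1988).

\bibitem[HN26]{HN} T.~Hofmann and J.~Nicholson, \emph{Second homotopy modules and infinite homotopy stable classes of four-manifolds}, arXiv:2611.31642.

\bibitem[KN26]{KN} D.~Kasprowski and J.~Nicholson, \emph{Simple homotopy types of smooth four-manifolds with finite fundamental group}, arXiv:2610.32706.

\bibitem[KNV24]{KNV} D.~Kasprowski, J.~Nicholson and S.~Vesel\'a, \emph{Stable equivalence relations on $4$-manifolds}, arXiv:2405.06637.

\bibitem[KPR22]{KPR} D.~Kasprowski, M.~Powell and A.~Ray, \emph{Counterexamples in $4$-manifold topology}, EMS Surv. Math. Sci. \textbf{9} (2022), 193--249.

\bibitem[KS77]{KiS} R.~C. Kirby and L.~C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Annals of Mathematics Studies 88, 1977.

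\bibitem[KP26]{KP} A.~Kupers and M.~Powell, \emph{Some remarks on $h$-cobordisms between smooth $4$-manifolds}, arXiv:2604.27635.

\bibitem[KS04]{KwS} S.~Kwasik and R.~Schultz, \emph{Toral and exponential stabilization for homotopy spherical spaceforms}, Math. Proc. Cambridge Philos. Soc. \textbf{137} (2004).

\bibitem[Lus91]{Lus} M.~Lustig, \emph{Nielsen equivalence and simple homotopy type}, Proc. London Math. Soc. (3) \textbf{62} (1991).

\bibitem[Met90]{Met} W.~Metzler, \emph{Die Unterscheidung von Homotopietyp und einfachem Homotopietyp bei zweidimensionalen Komplexen}, J. Reine Angew. Math. \textbf{403} (1990).

\bibitem[Mil66]{Mil} J.~Milnor, \emph{Whitehead torsion}, Bull. Amer. Math. Soc. \textbf{72} (1966).

\bibitem[ME22]{Mun} S.~Mu\~noz-Ech\'aniz, \emph{Mapping class groups of $h$-cobordant manifolds}, arXiv:2210.06573.

\bibitem[NNP23]{NNP} C.~Nagy, J.~Nicholson and M.~Powell, \emph{Simple homotopy types of even dimensional manifolds}, arXiv:2312.00322.

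\bibitem[NNP24]{NNP2} C.~Nagy, J.~Nicholson and M.~Powell, \emph{Generalised doubles and simple homotopy types of high dimensional manifolds}, arXiv:2409.03082.

\bibitem[Nov65]{Nov} S.~P. Novikov, \emph{Rational Pontrjagin classes. Homeomorphism and homotopy type of closed manifolds. I}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{29} (1965).

\bibitem[Tur88]{Tur} V.~G. Turaev, \emph{Homeomorphisms of geometric three-dimensional manifolds}, Mat. Zametki \textbf{43} (1988).

\bibitem[Wal99]{Wall} C.~T.~C. Wall, \emph{Surgery on compact manifolds}, 2nd ed., American Mathematical Society, 1999.

\bibitem[Wei81]{Weib} C.~A. Weibel, \emph{Mayer--Vietoris sequences and module structures on $NK_*$}, Algebraic $K$-theory (Evanston 1980), Lecture Notes in Mathematics 854, Springer, 1981.

\bibitem[Wei99]{Wein} S.~Weinberger, \emph{Higher $\rho$-invariants}, Tel Aviv Topology Conference: Rothenberg Festschrift, Contemp. Math. 231, 1999.

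\end{thebibliography}

\end{document}
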